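\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\setlist[enumerate,1]{label={\rm(\roman*)}}

\newcommand{\mc}{\mathcal}
\newcommand{\mls}{\mathscr}
\newcommand{\lra}{\longrightarrow}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\logs}{\mathscr{L}og}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
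\DeclareMathOperator{\tcofib}{tcofib}

\title{Log Hochschild homology for stable categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every additive invariant of stable categories a logarithmic version, defined without a log structure or a compactification. We deduce that the log Hochschild and cyclic homology of a projective degeneration, in any characteristic, are functors of the derived category of its generic fiber.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article we prove that logarithmic Hochschild homology is an invariant of categories. For a projective degeneration it can be recovered from the category of perfect complexes on the locus where the log structure is trivial. We approximate an arbitrary stable category by projective schemes, with algebraic $K$-theory supplying the morphisms, and identify the result by a universal computation on the stacks $[\mathbb A^r/\mathbb G_m^r]$.

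\subsection{}
Log Hochschild homology has been defined algebraically in \cite{Ro, BLPO}, and by means of the stacks $\logs$ by Olsson \cite{O}; the definitions are compared in \cite{St}. Both take the log scheme as input, and so the Morita invariance of the classical theory is lost. For instance, a Fourier--Mukai functor between two varieties over a $p$-adic field has no evident effect on the log Hochschild homology of their semistable models. Gyenge, Hablicsek, and Herr \cite{GHH} prove functoriality for log smooth pairs with respect to certain ``strong'' kernels given on the log product. In another direction, Vaintrob \cite{Va} and Lundemo \cite{Lu} look for a new category whose ordinary invariants are the logarithmic ones. We keep the category and change the invariant.

The closest earlier work is that of Annala, Hoyois, and Iwasa \cite{AHI}, who follow a suggestion of Lurie; see also \cite{AP}. From them we take the idea of a colocalization which leaves projective schemes unchanged and is computed by a cube of Gysin maps. Their construction is made for motivic spectra, and is computed when the compactification and the boundary strata are smooth over the base. This excludes the special fiber of a degeneration. The use of $K$-theory correspondences between regular arithmetic schemes goes back to Gillet and Soul\'e \cite{GS}, and the description of a logarithmic theory as the cofiber of a transfer to Hesselholt and Madsen \cite{HM}.

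\subsection{}\label{P:setup}
Let $R$ be a field or a Dedekind domain, let $S=\Spec(R)$, let $S^\circ\subset S$ be a dense open subset, and let $M_S$ be the log structure defined by its complement. For a log flat morphism $(X,M_X)\to(S,M_S)$ we write $HH((X,M_X)/(S,M_S))$ for the derived global sections of the Hochschild complex of \cite{O}. It carries an action of the circle, whose homotopy orbits compute log cyclic homology.

Let $U\subset X$ be the locus where $M_X$ is trivial. We call $(X,M_X)$ a \emph{model} of $U$ if $X$ is flat and projective over $S$ and one of the following holds:
\begin{enumerate}[(a)]
\item $X$ is regular, $M_X$ is defined by a divisor with simple normal crossings, and $(X,M_X)$ is log flat over $(S,M_S)$.
\item $M_X$ is a Zariski fs log structure and $(X,M_X)$ is log smooth over $(S,M_S)$.
\end{enumerate}
Log flatness in (a) is automatic if $R$ is a field, or if $R$ is a discrete valuation ring and $S^\circ$ is the generic point (Remark~\ref{R:flat}). In particular, we allow multiplicities divisible by the residue characteristic.

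\begin{thm}\label{T:main}
There is a lax symmetric monoidal additive invariant $HH^{\log}$, defined on all $S^\circ$-linear stable categories and taking values in complexes of $R$-modules with circle action, such that for every model $(X,M_X)$ of a scheme $U$ there is an isomorphism
$$
HH^{\log}(\Perf(U))\simeq HH((X,M_X)/(S,M_S))
$$
of commutative algebras with circle action.
\end{thm}

\subsection{}
The theorem and its proof have the following consequences:
\begin{enumerate}
\item (Functoriality) Every $R$-linear exact functor $\Perf(U)\to\Perf(U')$ acts on the log Hochschild and cyclic homology of any two models. No extension of its kernel to the models is needed.

\item (Special fibers) Over a discrete valuation ring, the log Hochschild and cyclic homology of the special fiber are derived invariants of the generic fiber.

\item (Lattices) The Hochschild homology of a semiorthogonal component of a variety with projective strictly semistable reduction has an integral structure which depends only on the abstract category. The Mukai pairing on it is perfect.

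\item (Other invariants) Every additive invariant $E$ over a Noetherian ring has a logarithmic version $E^{\log}$. It has localization sequences on categories of coherent sheaves, and is computed on $\Perf(U)$ by the Gysin cube of any regular projective compactification with simple normal crossings boundary.

\item (Topological version) For $E=THH$ the result is topological Hochschild homology relative to a toric stack, a theory of the kind suggested in the introduction of \cite{O}. It receives a multiplicative cyclotomic trace from $K(U)$.
\end{enumerate}

\begin{rem}
We use neither weak factorization nor resolution of singularities beyond the toric case. The complex $HH^{\log}(\Perf(U))$ is defined whether or not $U$ has a model, but we do not prove that its homology groups are finitely generated when no model is known.
\end{rem}

\subsection{Conventions}
Categories are $\infty$-categories, and functors, tensor products, and fiber products are derived. Schemes and stacks are classical unless stated otherwise. We choose universes so that the domain of an invariant is small relative to its target. A divisor on a regular scheme has \emph{simple normal crossings} if its components are Zariski locally cut out by part of a regular system of parameters.

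\section{Definition of logarithmic invariants}\label{S:def}

\subsection{}
Let $\Cat^{\mathrm{perf}}$ be the category of small idempotent complete stable categories. Let $\mc E$ be a commutative algebra in $\Cat^{\mathrm{perf}}$ all of whose objects are dualizable, and let $\Cat(\mc E)$ be the category of $\mc E$-modules. We write $\Fun_{\mc E}(A,B)$ for its internal Hom.

Let $\mc D$ be a presentable stable category. A functor $E\colon\Cat(\mc E)\to\mc D$ is an \emph{additive invariant} if $E(A)\oplus E(B)\to E(C)$ is an isomorphism for every $\mc E$-linear semiorthogonal decomposition $C=\langle A,B\rangle$. We impose no condition on filtered colimits. Additive invariants form a presentable stable category, in which limits and colimits are computed objectwise. If $\mc D$ is presentably symmetric monoidal, we say \emph{multiplicative} for lax symmetric monoidal.

Let $K$ denote connective algebraic $K$-theory. Each $A\in\Cat(\mc E)$ defines an additive invariant with values in spectra
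$$
K_A:=K(\Fun_{\mc E}(A,-)).
$$

\begin{lem}\label{L:yoneda}
For an additive invariant $E$ and an object $d\in\mc D$, evaluation at the class of the identity functor gives an isomorphism
$$
\Map(K_A\otimes d,E)\simeq\Map(d,E(A)).
$$
\end{lem}

\begin{proof}
Composing $E$ with the mapping spectrum from $d$, we may assume that $\mc D$ is the category of spectra and $d$ is the sphere. The universal property of $K$-theory \cite[Theorem~1.3 and Section~10]{BGT} states that, for an additive invariant $F$ on $\Cat^{\mathrm{perf}}$, the spectrum of maps $K\to F$ is the value of $F$ on finite spectra. It is stated there for $F$ preserving filtered colimits. Since $K$ preserves them, the general case follows on replacing $F$ by the left Kan extension of its restriction to compact objects.

The functor $\Fun_{\mc E}(A,-)\colon\Cat(\mc E)\to\Cat^{\mathrm{perf}}$ has the left adjoint $A\otimes-$, so $K_A$ is the left Kan extension of $K$ along $A\otimes-$. Now take $F=E(A\otimes-)$.
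\end{proof}

\subsection{}
Fix a set $\mc P$ of objects of $\Cat(\mc E)$ which contains the unit and is closed under tensor products. A map of additive invariants is a \emph{$\mc P$-equivalence} if it is an isomorphism on each member of $\mc P$. An additive invariant is \emph{cellular} if it lies in the subcategory generated under colimits by the $K_P\otimes d$ with $P\in\mc P$ and $d\in\mc D$. This subcategory is presentable, so its inclusion has a right adjoint.

\begin{defn}
The \emph{logarithmic version} $E^{\log}$ of $E$ is the image of $E$ under this right adjoint.
\end{defn}

\begin{prop}\label{P:formal}
\leavevmode
\begin{enumerate}
\item If $F$ is cellular and $E'\to E$ is a $\mc P$-equivalence, then every map $F\to E$ lifts to $E'$, uniquely up to contractible choice. The counit $E^{\log}\to E$ is the unique $\mc P$-equivalence from a cellular invariant to $E$.
\item If $\Phi\colon\mc D\to\mc D'$ preserves colimits, then $\Phi\circ E^{\log}\simeq(\Phi\circ E)^{\log}$.
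\item If $E$ is multiplicative, then so are $E^{\log}$ and the counit. The lifting property in {\rm(i)} also holds for multiplicative invariants and multiplicative maps.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{L:yoneda}, a map is a $\mc P$-equivalence if and only if it induces an isomorphism on maps from each $K_P\otimes d$, or equivalently from each cellular invariant. This proves (i). Statement (ii) follows, because $\Phi$ preserves cellular invariants and $\mc P$-equivalences.

For (iii), give the category of all functors $\Cat(\mc E)\to\mc D$ the Day convolution. Its commutative algebras are the multiplicative functors \cite[Section~2.2.6]{HA}. The internal Hom from $\Sigma^\infty_+\Map(A,-)$ to $E$ is $E(A\otimes_{\mc E}-)$, which is additive when $E$ is. Hence the localization onto additive invariants is symmetric monoidal. By Lemma~\ref{L:yoneda} it takes $\Sigma_+^\infty\Map(A,-)\otimes d$ to $K_A\otimes d$, so the product of $K_P\otimes d$ and $K_Q\otimes e$ is $K_{P\otimes Q}\otimes d\otimes e$. The cellular invariants therefore form a symmetric monoidal subcategory, and the adjunction passes to commutative algebras.
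\end{proof}

\section{D\'evissage}

\subsection{}\label{P:base}
Let $\mls S$ be the stack quotient of a Noetherian affine scheme by a split torus, possibly trivial. We take $\mc E=\Perf(\mls S)$ and write $\Cat(\mls S)$ for $\Cat(\mc E)$.

Call a derived stack $Z$ over $\mls S$ \emph{projective} if it admits a closed immersion into some $\mathbb P^n_{\mls S}$ and the homotopy sheaves of $\mls O_Z$ are coherent. These are closed under products over $\mls S$, and we have
$$
\Perf(Z)\otimes_{\mc E}\Perf(Z')\simeq\Perf(Z\times_{\mls S}Z')
$$
by \cite[Theorem~1.2]{BFN}. Until Section~\ref{S:THH}, the set $\mc P$ consists of the categories $\Perf(Z)$ with $Z$ projective.

For a stack $Y$ which is schematic, separated, and of finite type over $\mls S$, let $\Coh(Y)\in\Cat(\mls S)$ be the category of bounded complexes with coherent cohomology. We use the same notation for the derived stack $Z\times_{\mls S}Y$. The next lemma is the projective case of a result of Ben-Zvi, Nadler, and Preygel \cite{BNP}.

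\begin{lem}\label{L:coh}
If $Z$ is projective, then $\Fun_{\mc E}(\Perf(Z),\Coh(Y))\simeq\Coh(Z\times_{\mls S}Y)$. This is compatible with pushforward along closed immersions in $Y$ and with restriction to open substacks of\, $Y$.
\end{lem}

\begin{proof}
Let $q$ be the projection to $Y$. By \cite{BFN}, the linear exact functors $\Perf(Z)\to\Qcoh(Y)$ correspond to objects $F\in\Qcoh(Z\times_{\mls S}Y)$ through the formula $P\mapsto q_*(F\otimes P)$, with the stated compatibilities.

Embed $Z$ in $\mathbb P^n_{\mls S}$. The line bundles $\mls O(-i)$ for $0\leq i\leq n$ generate $\Perf(Z)$ over $\mc E$. So the functor lands in $\Coh(Y)$ if and only if the $q_*F(-i)$ do. By Beilinson's resolution of the diagonal, this holds if and only if the pushforward of $F$ to $\mathbb P^n_Y$ is bounded and coherent. That is equivalent to the same property for $F$.
\end{proof}

\subsection{}\label{P:cube}
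Let $D_1,\dots,D_r\subset Y$ be closed substacks, and let $U$ be the complement of their union. For $I\subset\{1,\dots,r\}$ let $D_I$ be the classical intersection of the $D_i$ with $i\in I$, so that $D_\emptyset=Y$. The pushforward functors make $I\mapsto\Coh(D_I)$ a cube in $\Cat(\mls S)$. Its restriction to $U$ is zero except at $I=\emptyset$. Every additive invariant $F$ therefore has a natural map from the total cofiber
\begin{equation}\label{E:cube}
\tcofib_I F(\Coh(D_I))\lra F(\Coh(U)).
\end{equation}

\begin{thm}\label{T:dev}
If $F$ is cellular, then \eqref{E:cube} is an isomorphism. In particular, for every additive invariant $E$ and closed substack $D\subset Y$, there is a cofiber sequence
$$
E^{\log}(\Coh(D))\lra E^{\log}(\Coh(Y))\lra E^{\log}(\Coh(Y-D)).
$$
\end{thm}

\begin{proof}
Both sides of \eqref{E:cube} preserve colimits in $F$, so we may take $F=K_{\Perf(Z)}$ with $Z$ projective. The category $\Coh(Z\times_{\mls S}Y)$ has a bounded $t$-structure, whose heart is the category of coherent sheaves on the classical truncation $(Z\times_{\mls S}Y)_{\mathrm{cl}}$. By the theorem of the heart \cite{Ba}, such a category has the same $K$-theory as its heart. Lemma~\ref{L:coh} thus gives
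$$
F(\Coh(Y))\simeq G((Z\times_{\mls S}Y)_{\mathrm{cl}}).
$$
This is compatible with the functors in Section~\ref{P:cube}, as they are $t$-exact.

For $r=1$ the claim is now Quillen's localization sequence in $G$-theory \cite[Sections~5 and~7]{Q}. In general, taking cofibers in the last direction produces the cube for $Y-D_r$ and the first $r-1$ substacks, and we conclude by induction.
\end{proof}

\begin{cor}\label{C:gysin}
Let $X$ be regular and projective over $\mls S$, let $D\subset X$ be a divisor with simple normal crossings and components $D_1,\dots,D_r$, and set $U=X-D$. Then for every additive invariant $E$ we have
$$
E^{\log}(\Perf(U))\simeq\tcofib_I E(\Perf(D_I)).
$$
\end{cor}

\begin{proof}
Since $U$ and the $D_I$ are regular, their categories $\Coh$ and $\Perf$ agree. Since the $D_I$ are projective, $E^{\log}$ and $E$ agree on them.
\end{proof}

\begin{example}\label{E:dvr}
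For a discrete valuation ring $R$ with fraction field $L$ and residue field $\kappa$, we get a cofiber sequence
$$
E(\Perf(\kappa))\lra E(\Perf(R))\lra E^{\log}(\Perf(L)).
$$
For $E=THH$ this has the form of the sequence in \cite{HM}. Lundemo \cite{Lu} identifies the cofiber of this transfer with the log $THH$ of Rognes.
\end{example}

\section{Relation with toric stacks}\label{S:toric}

\subsection{}\label{P:relHH}
Let $\mls T$ be a stack as in Section~\ref{P:base}. Hochschild homology relative to $\mls T$ is a symmetric monoidal additive invariant
$$
\bH\colon\Cat(\mls T)\lra\Qcoh(\mls T)^{BS^1}
$$
which commutes with base change in $\mls T$; see \cite[Sections~2--4]{HSS}. For a quasi-compact separated scheme $X$ over $\mls T$, put
$$
HH(X/\mls T):=\Gamma(\mls T,\bH(\Perf(X))).
$$

On an affine scheme $\Spec(B)\to\mls T$, the complex $\bH(\Perf(X))$ becomes the Hochschild homology of $X_B$ over $B$. This is the cohomology of the sheafified cyclic bar construction \cite{Ke}. By descent we obtain two facts. First, if $X\to\mls T$ is flat, then $HH(X/\mls T)$ with its circle action is the complex defined in \cite[Sections~3 and~8]{O}. Second, in general we have
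\begin{equation}\label{E:loops}
HH(X/\mls T)\simeq\Gamma(\mc L(X/\mls T),\mls O),\qquad
\mc L(X/\mls T):=X\times_{X\times_{\mls T}X}X.
\end{equation}
The relative loop space $\mc L(X/\mls T)$ is affine over $X$, and its formation commutes with fiber products of arrows $X\to\mls T$.

If $\mls T$ lies over a ring $k$, then applying $\bH$ to the action $C\otimes_k\Perf(\mls T)\to C$ gives, by adjunction, a multiplicative transformation
\begin{equation}\label{E:abs}
HH(C/k)\lra\Gamma(\mls T,\bH(C)),\qquad C\in\Cat(\mls T).
\end{equation}

\subsection{}\label{P:aug}
For the rest of this section $k$ is a regular Noetherian ring, $H$ denotes $HH(-/k)$, and all algebras carry a circle action. Let $\mls A=[\mathbb A_k^r/\mathbb G_m^r]$, let $\mls A_I\subset\mls A$ be the intersections of the coordinate divisors, and let $\mls A^\circ=\Spec(k)$ be the open stratum. The category $\Perf(\mls A^\circ)$ is a commutative algebra in $\Cat(\mls A)$, so
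$$
\mls B:=\bH^{\log}(\Perf(\mls A^\circ))
$$
is a commutative algebra in $\Qcoh(\mls A)^{BS^1}$. We construct an augmentation of it.

View $\Qcoh(\mls A)$ as the category of $\mathbb Z^r$-graded modules over $k[t]=k[t_1,\dots,t_r]$. The modules with weights in $\mathbb N^r$ form a symmetric monoidal subcategory. Its inclusion has a right adjoint, which discards the other weights and takes $k[t^{\pm1}]$ to $k[t]$. Each $\bH(\Perf(\mls A_I))$ lies in this subcategory, being the cyclic bar construction of $k[t]/(t_i)_{i\in I}$ over $k[t]$. By Corollary~\ref{C:gysin}, so does $\mls B$. Hence the counit $\mls B\to\bH(\Perf(\mls A^\circ))=k[t^{\pm1}]$ lifts uniquely to a map of commutative algebras
$$
\varepsilon\colon\mls B\lra k[t]=\mls O_{\mls A}.
$$

\subsection{}\label{P:cX}
Let $X$ be a quasi-compact separated scheme over $\mls A$. Define a multiplicative additive invariant on $\Cat(\mls A)$ by
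$$
H_X(C):=H(C\otimes_{\Perf(\mls A)}\Perf(X)).
$$
By \eqref{E:abs} it maps to $\Gamma(\mls A,\bH(-)\otimes\bH(\Perf(X)))$. Proposition~\ref{P:formal} lifts this map uniquely to a multiplicative map
$$
\beta_X\colon H_X^{\log}\lra\Gamma(\mls A,\bH^{\log}(-)\otimes\bH(\Perf(X))).
$$
Evaluating at $\Perf(\mls A^\circ)$ and composing with $\varepsilon$, we get a map of $H(X)$-algebras
$$
c_X\colon H_X^{\log}(\Perf(\mls A^\circ))\lra HH(X/\mls A),
$$
natural in $X$.

\begin{prop}\label{P:c}
The map $c_X$ is an isomorphism.
\end{prop}

\begin{proof}
By Corollary~\ref{C:gysin} applied to $\mls A$, the source is $\tcofib_IH(X\times_{\mls A}\mls A_I)$. Both sides therefore satisfy Zariski descent in $X$. So we may assume that $X$ is affine and that $X\to\mls A$ lifts to $\mathbb A=\mathbb A^r_k$.

Both sides are then obtained from the corresponding algebras for $\mathbb A$ by base change along $H(\mathbb A)\to H(X)$. For the source this can be checked at each vertex of the cube, where it holds because $H$ preserves pushouts of commutative algebras. For the target it follows from \eqref{E:loops} and the fiber product of affine derived schemes
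$$
\mc L(X/\mls A)\simeq\mc L(X/k)\times_{\mc L(\mathbb A/k)}\mc L(\mathbb A/\mls A).
$$
We may thus assume that $X=\mathbb A$.

On the torus $T\subset\mathbb A$ both sides are $H(T)$, and $c_T$ is the identity. It therefore suffices to show that restriction to $T$ identifies the homotopy groups of each side with the forms in $\Omega^*_{T/k}$ having log poles along $\mathbb A-T$. For the target this is the HKR isomorphism \cite[Proposition~7.3]{O} for the smooth morphism $\mathbb A\to\mls A$.

The source is the tensor product over $k$ of $r$ copies of the cofiber $Q$ of the pushforward $H(k)\to H(k[t])$ in one variable, compatibly with restriction to $T$. So we may assume that $r=1$. The pushforward vanishes on $\pi_0$, because it does so after inverting $t$. Hence $\pi_0Q=k[t]$, we have an exact sequence
$$
0\lra k[t]\,dt\lra\pi_1Q\lra k\lra0,
$$
and the other homotopy groups vanish. Now $K(k[t^{\pm1}])$ is the cofiber of the pushforward $K(k)\to K(k[t])$, so the Dennis trace maps it to $Q$. The unit $t\in K_1(k[t^{\pm1}])$ gives an element of $\pi_1Q$ which maps to $\pm1\in k$ and restricts to $dt/t$ on $T$. It follows that $\pi_1Q$ maps isomorphically onto $k[t]\,dt/t$.
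\end{proof}

\subsection{}
Let $R$ be a Noetherian $k$-algebra, and regard $H$ as a multiplicative invariant on $\Cat(R)$. By a \emph{pair} we mean a regular projective $R$-scheme $X$ with a divisor $D$ having simple normal crossings. The components of $D$ define a morphism $X\to\mls A_X:=[\mathbb A^r_k/\mathbb G_m^r]$.

A morphism of pairs $(X',D')\to(X,D)$ is an $R$-morphism taking $X'-D'$ into $X-D$. Each component of $D$ then pulls back to a sum of components of $D'$. The multiplicities define a morphism $g\colon\mls A_{X'}\to\mls A_X$ under $X'\to X$, compatibly with composition.

\begin{thm}\label{T:abs}
For a pair $(X,D)$ with $U=X-D$, there is an isomorphism
$$
H^{\log}(\Perf(U))\simeq HH(X/\mls A_X)
$$
of commutative algebras with circle action, natural in the pair.
\end{thm}

\begin{proof}
Write $\mls A=\mls A_X$, and consider the multiplicative functor
$$
b\colon\Cat(\mls A)\lra\Cat(R),\qquad C\longmapsto C\otimes_{\Perf(\mls A)}\Perf(X).
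$$
It preserves semiorthogonal decompositions. If $Z$ is projective over $\mls A$, then $Z\times_{\mls A}X$ is projective over $R$. Hence $H^{\log}\circ b\to H\circ b=H_X$ is a $\mc P$-equivalence, and the counit of $H_X$ lifts uniquely to a multiplicative map
$$
\alpha_X\colon H_X^{\log}\lra H^{\log}\circ b.
$$
This map is again a $\mc P$-equivalence.

Local equations of the $D_i$ form a regular sequence, so $X\times_{\mls A}\mls A_I=D_I$. Thus $b$ takes the cube of Section~\ref{P:cube} for $\mls A$, together with its restriction to $\mls A^\circ$, to the cube for $X$ together with its restriction to $U$. By Theorem~\ref{T:dev}, applied once over $\mls A$ and once over $R$, the value of $\alpha_X$ on $\Perf(\mls A^\circ)$ is the total cofiber of its values on the $\Perf(\mls A_I)$. It is therefore an isomorphism. With Proposition~\ref{P:c} we obtain isomorphisms
$$
H^{\log}(\Perf(U))\xleftarrow{\ \alpha_X\ }H_X^{\log}(\Perf(\mls A^\circ))\xrightarrow{\ c_X\ }HH(X/\mls A).
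$$

It remains to prove naturality. For a morphism of pairs, base change along $g$ preserves projective stacks. By Proposition~\ref{P:formal}, the pullback maps lift uniquely to multiplicative maps
$$
H_X^{\log}\lra H_{X'}^{\log}\circ g^*,\qquad g^*\circ\bH^{\log}\lra\bH^{\log}\circ g^*.
$$
These commute with $\alpha$ and $\beta$, since in each square the two composites lift the same map from a cellular invariant along a $\mc P$-equivalence. Evaluate on $\Perf(\mls A_X^\circ)$ and restrict from $g^{-1}(\mls A_X^\circ)$ to $\mls A_{X'}^\circ$. The resulting map $g^*\mls B_X\to\mls B_{X'}$ commutes with the augmentations, by the uniqueness in Section~\ref{P:aug}, because $g^*$ preserves nonnegativity of weights. All of these lifts are unique up to contractible choice, so they are coherently compatible with composition.
\end{proof}

\section{The relative theory}

We return to the notation of Section~\ref{P:setup}, and apply Section~\ref{S:toric} with $k=R$. Thus $H=HH(-/R)$.

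\subsection{}
Set $\Lambda:=H^{\log}(\Perf(S^\circ))$. By Corollary~\ref{C:gysin} this is the cofiber of a map from a connective torsion complex to $R$. So $\Lambda$ is connective with $\pi_0\Lambda=R$, and there is a unique map of commutative $R$-algebras with circle action $\Lambda\to R$.

An object $C\in\Cat(S^\circ)$ is a module over $\Perf(S^\circ)$ in $\Cat(R)$. Hence $H^{\log}(C)$ is a $\Lambda$-module.

\begin{defn}
The \emph{log Hochschild homology} of $C\in\Cat(S^\circ)$ is
$$
HH^{\log}(C):=H^{\log}(C)\otimes_\Lambda R.
$$
\end{defn}

This is a multiplicative additive invariant, and $HH^{\log}(\Perf(S^\circ))=R$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
First let $X$ be a nonempty model of type (a). Then $X\to S$ is a morphism of pairs, where $S$ has the boundary $S-S^\circ$. Set
$$
\mls T:=\mls A_X\times_{\mls A_S}S.
$$
The arrow $X\to\mls T$ is the fiber product of the arrows $X\to\mls A_X$ and $S\to S$ over $S\to\mls A_S$. Therefore
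$$
\mc L(X/\mls T)\simeq\mc L(X/\mls A_X)\times_{\mc L(S/\mls A_S)}S.
$$
Since $\mc L(S/\mls A_S)$ is affine, Theorem~\ref{T:abs} and its naturality give
$$
HH^{\log}(\Perf(U))\simeq HH(X/\mls A_X)\otimes_{HH(S/\mls A_S)}R\simeq HH(X/\mls T).
$$

The map $\mls A_X\to\mls A_S$ is given by nonconstant monomials in disjoint sets of variables. It is therefore flat, and $\mls T$ is classical. Locally on $S$, it is the toric stack attached to the injection $\mathbb N^s\to\mathbb N^r$ defined by these monomials. By \cite[Corollary~5.25]{O03}, the map $\mls T\to\logs_{(S,M_S)}$ is \'etale. In particular $X\to\mls T$ is flat. By \cite[Corollary~4.3]{O}, the Hochschild complex is unchanged when the base stack is replaced by one \'etale over it. Together with Section~\ref{P:relHH} this gives
$$
HH(X/\mls T)\simeq HH((X,M_X)/(S,M_S)).
$$
These isomorphisms are natural for morphisms of models of type (a).

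Now let $X$ be of type (b). Then $X$ is log regular \cite[Theorem~8.2]{Ka}, so there is a log blowup $\pi\colon X'\to X$ with $X'$ regular and with simple normal crossings boundary \cite{Ni}. This is a model of $U$ of type (a). The map $\pi$ is log \'etale, and $R\pi_*\mls O_{X'}=\mls O_X$ by \cite[Theorem~11.3]{Ka}. By the HKR isomorphism, the Hochschild homology sheaves on $X$ and on $X'$ are the locally free sheaves of log differential forms. The projection formula then shows that $\pi^*$ is an isomorphism on log Hochschild homology.
\end{proof}

\begin{rem}\label{R:flat}
Suppose that $R$ is a field, or a discrete valuation ring with $S^\circ$ its generic point. Then the flatness of $X\to\mls T$ follows from the other conditions in (a). Indeed, let $x\in X$, and let $I$ index the components of the boundary through $x$. The $t_i$ with $i\in I$ form a regular sequence on both $\mls T$ and $X$. Near the image of $x$, their zero locus in $\mls T$ is a gerbe over a field, and any morphism to such a gerbe is flat. The local criterion of flatness applies.
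\end{rem}

\begin{cor}\label{C:functor}
Let $X$ and $X'$ be models of\, $U$ and $U'$. Every $R$-linear exact functor $\Phi\colon\Perf(U)\to\Perf(U')$ induces a circle-equivariant map
$$
HH((X,M_X)/(S,M_S))\lra HH((X',M_{X'})/(S,M_S)),
$$
compatibly with composition. Up to homotopy it depends only on the class of\, $\Phi$ in $K_0$ of the functor category. If\, $\Phi$ is an equivalence, then the log Hochschild and cyclic homology of $X$ and $X'$ are isomorphic, and so are those of their fibers over each point of $S$.
\end{cor}

\begin{proof}
An $R$-linear functor between $S^\circ$-linear categories is $S^\circ$-linear, so we may apply $HH^{\log}$. The assertion about $K_0$ is Lemma~\ref{L:yoneda}. A model is flat over both $\logs_{(S,M_S)}$ and $S$, so the terms of its cyclic bar complexes are flat over $R$. Its log Hochschild homology therefore commutes with passage to fibers.
\end{proof}

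\begin{rem}
Suppose that the models are log smooth of relative dimension $d$, with $d!$ invertible in $R$. The maps $a_0\otimes\cdots\otimes a_j\mapsto\frac1{j!}a_0\,da_1\cdots da_j$ for $j\leq d$ split the Hochschild complex. Hence each of the $R$-modules
$$
\bigoplus_{j-q=n}H^q\bigl(X,\Omega^j_{(X,M_X)/(S,M_S)}\bigr),
$$
including its torsion, is a derived invariant of $U$. The same holds for the corresponding sums of log Hodge numbers of the fibers.
\end{rem}

\subsection{}
For the rest of this section let $R$ be a discrete valuation ring with fraction field $L$ and residue field $\kappa$, and let $S^\circ=\Spec(L)$. Call $C\in\Cat(L)$ \emph{semistable} if it is a retract of $\Perf(X_L)$ for some projective strictly semistable $R$-scheme $X$. Semiorthogonal components of $\Perf(X_L)$ are examples.

\begin{thm}\label{T:lattice}
Let $C$ and $C'$ be semistable.
\begin{enumerate}
\item The complex $HH^{\log}(C)$ is perfect over $R$, and $HH^{\log}(C)\otimes_RL\simeq HH(C/L)$.
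\item The map $HH^{\log}(C)\otimes_RHH^{\log}(C')\to HH^{\log}(C\otimes_LC')$ is an isomorphism.
\item The Hom functor of $C$ induces a perfect pairing
$$
HH^{\log}(C^{\mathrm{op}})\otimes_RHH^{\log}(C)\lra R.
$$
\end{enumerate}
\end{thm}

\begin{proof}
Since $\Lambda\otimes_RL=L$, the counit gives a natural map $HH^{\log}(C)\otimes_RL\to HH(C/L)$. Statements (i) and (ii) thus pass to retracts, and we may take $C=\Perf(X_L)$ and $C'=\Perf(X'_L)$.

Perfectness follows from Theorem~\ref{T:main} and the HKR isomorphism. The rest of (i) follows from Corollary~\ref{C:gysin}, as the terms with $I\neq\emptyset$ are torsion.

For (ii), the scheme $X\times_SX'$ with the product log structure is a model of type (b). Choose a log blowup $W$ of it which is of type (a). Apply naturality to the projections $W\to X$ and $W\to X'$. This identifies the map in (ii) with the external product for the log schemes $X$ and $X'$, followed by pullback to $W$. The external product is an isomorphism by the HKR isomorphism and the K\"unneth formula for coherent cohomology. The pullback was shown to be an isomorphism in the proof of Theorem~\ref{T:main}.

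For (iii), the category $C$ is dualizable in $\Cat(L)$, being a retract of the smooth and proper category $\Perf(X_L)$. Its dual $C^{\mathrm{op}}$ is again semistable. By (ii), the coevaluation induces a map
$$
R\lra HH^{\log}(C)\otimes_RHH^{\log}(C^{\mathrm{op}}).
$$
The triangle identities for this map and the pairing follow from those for $C$, since $HH^{\log}$ is multiplicative.
\end{proof}

\begin{example}
The invariant detects wild ramification of Brauer classes. Let $L$ have characteristic $0$ and $\kappa$ characteristic $2$, and let $a,b\in R^\times$ have $2$-independent residues. Let $\Delta$ be the quaternion algebra $(a,b)$ over $L$, and let $X\subset\mathbb P^2_R$ be the conic $z^2=ax^2+by^2$.

The fiber $X_\kappa$ is regular, since the absolute differential $x^2da+y^2db$ of its equation vanishes nowhere on it. So $X$ is a model of type (a), and its log structure is pulled back from $S$. The decomposition $\Perf(X_L)=\langle\Perf(L),\Perf(\Delta)\rangle$ gives
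$$
HH(X/R)\simeq R\oplus HH^{\log}(\Perf(\Delta)).
$$
We have $\Omega^1_{X_\kappa/\kappa}=\Omega^1_{\mathbb P^2}|_{X_\kappa}$, whose $H^1$ has dimension $4$ by the Euler sequence. Hence $HH(X_\kappa/\kappa)$ is connective, and its $\pi_0$ has dimension $5$. It follows that $\pi_0HH^{\log}(\Perf(\Delta))$ is an $R$-module of rank $1$ requiring four generators, although $HH(\Delta/L)=L$. By Theorem~\ref{T:lattice}, the category $\Perf(\Delta)$ is not semistable: a connective perfect complex with connective dual is free, and $\Delta\simeq\Delta^{\mathrm{op}}$.
\end{example}

\section{Topological Hochschild homology}\label{S:THH}

\subsection{}
We now replace $k$ by the sphere spectrum $\mathbb S$. Let $\mls A=[\mathbb A^r_{\mathbb S}/\mathbb G_m^r]$ be formed with the spherical monoid algebras, so that $\mc E=\Perf(\mls A)$ consists of the compact $\mathbb Z^r$-graded $\mathbb S[\mathbb N^r]$-modules. For a scheme $X$ over $\mls A$, define $THH(X/\mls A)$ as in Section~\ref{P:relHH}.

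The theorem of the heart does not apply to $\mc E$. We therefore use a smaller set $\mc P\subset\Cat(\mc E)$, consisting of the finite tensor products of the categories $\Perf(\mls A_{\{i\}})$, with repetitions allowed.

\begin{lem}\label{L:sphere}
For this set $\mc P$ and every additive invariant $E$ on $\Cat(\mc E)$, we have
$$
E^{\log}(\Perf(\mls A^\circ))\simeq\tcofib_IE(\Perf(\mls A_I)).
$$
\end{lem}

\begin{proof}
As in Theorem~\ref{T:dev}, it suffices to treat $K_P$ for $P\in\mc P$, one coordinate at a time. Let $Y$ be a product of $r-1$ factors, each equal to $B\mathbb G_m$, $[\mathbb A^1/\mathbb G_m]$, or the open point. We must show that $K_P$ takes
\begin{equation}\label{E:three}
\Perf(Y\times B\mathbb G_m)\lra\Perf(Y\times[\mathbb A^1/\mathbb G_m])\lra\Perf(Y)
\end{equation}
to a cofiber sequence.

The category $P$ consists of the compact modules over an algebra $B'\otimes B$. Here $B'$ comes from the first $r-1$ coordinates, and $B$ is the $m$-fold tensor power of $\mathbb S$ over $\mathbb S[t]$ for some $m\geq0$. A linear functor out of $P$ is an object of the target with an action of this algebra. Let $\mc C$ be the category of $B'$-modules whose underlying object lies in $\Perf(Y)$. A functor from $P$ to the middle term of \eqref{E:three} is then a graded $B$-module $(M_n)$ in $\mc C$, with $M_n=0$ for $n\ll0$ and $t\colon M_n\to M_{n+1}$ invertible for $n\gg0$.

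If $m=0$, the weights and the cofibers of $t$ give semiorthogonal decompositions of the first two functor categories. The resulting sequence is
$$
\bigoplus_{\mathbb Z}K(\mc C)\xrightarrow{\ 1-\mathrm{shift}\ }\bigoplus_{\mathbb Z}K(\mc C)\xrightarrow{\ \mathrm{sum}\ }K(\mc C),
$$
which is a cofiber sequence.

If $m>0$, then $t$ acts by zero. The third functor category vanishes, and the first two consist of graded modules with finitely many nonzero weights, over $B\otimes_{\mathbb S[t]}\mathbb S$ and over $B$ respectively. Both algebras have nonnegative weights, with $\mathbb S$ in weight $0$. The weight filtration therefore identifies both $K$-theory spectra with $\bigoplus_{\mathbb Z}K(\mc C)$, and the map between them with the identity.
\end{proof}

\begin{thm}\label{T:THH}
Let $(X,D)$ be a pair over a Noetherian ring $R$, with $U=X-D$. Form $THH^{\log}$ on $\Cat(R)$ using projective derived $R$-schemes. Then
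$$
THH^{\log}(\Perf(U))\simeq THH(X/\mls A)
$$
as commutative ring spectra with circle action.
\end{thm}

\begin{proof}
With Lemma~\ref{L:sphere} in place of Corollary~\ref{C:gysin}, Sections~\ref{P:aug} and~\ref{P:cX} define $\varepsilon$ and $c_X$ for $H=THH$. The reductions in the proof of Proposition~\ref{P:c} bring us to the case $X=\mathbb A^r_{\mathbb S}$. There both sides are connective, so we may check that $c_X$ is an isomorphism after tensoring with $\mathbb Z$. It then becomes a map between the two complexes computed in that proof for $k=\mathbb Z$, and it is the identity on the torus. By that computation it is an isomorphism.

The functor $b$ takes each member of $\mc P$ to the perfect complexes on a derived intersection of components of $D$, which is projective over $R$. So $\alpha_X$ is defined as in the proof of Theorem~\ref{T:abs}. It is an isomorphism on $\Perf(\mls A^\circ)$ by Lemma~\ref{L:sphere} and Theorem~\ref{T:dev}.
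\end{proof}

\begin{cor}
The spectrum $THH(X/\mls A)$ has the structure of a commutative cyclotomic ring spectrum, whose underlying cyclotomic spectrum is a functor of the $R$-linear category $\Perf(U)$. Let $TC(X/\mls A)$ be its topological cyclic homology. Then the cyclotomic trace of\, $U$ factors through maps of commutative ring spectra
$$
K(U)\lra TC(X/\mls A)\lra TC(U).
$$
\end{cor}

\begin{proof}
Regard $THH$ as a multiplicative invariant with values in cyclotomic spectra \cite{NS}. The forgetful functor preserves colimits, so by Proposition~\ref{P:formal} the resulting $THH^{\log}$ lifts the one in Theorem~\ref{T:THH}. The map $TC\circ THH^{\log}\to TC$ is a multiplicative $\mc P$-equivalence of additive invariants on $\Cat(R)$. Since $K=K_{\Perf(R)}$ is cellular, the trace lifts uniquely along it.
\end{proof}

\begin{rem}
A logarithmic cyclotomic trace has also been constructed by Park \cite{Pa}, using logarithmic motivic homotopy theory. We have not compared our Frobenius maps or our trace with the ones used there.
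\end{rem}

\end{document}
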